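\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\di}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A Bogomolov theorem for post-critically finite endomorphisms and its application to higher arithmetic degrees}
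\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a post-critically finite polarized endomorphism of a normal projective variety over $\ov{\Q}$. We prove that a subvariety, of any dimension and codimension, has canonical height zero if and only if its preperiodic points are Zariski dense in it. For these maps, the dynamical Bogomolov problem is therefore equivalent to the dynamical Manin--Mumford problem. The same holds for iterated skew products over them.

The main new tool applies to every polarized endomorphism: on a subvariety of height zero with dense orbit, each divisor with non-dense orbit has height exactly zero.

As an application, we characterize the subvarieties $V$ with $\alpha_{k+1}(f,V)=\alpha_{k+1}(f)$, which answers a question of Song for these maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Intro}

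Let $X$ be a projective variety of dimension $d$ over $\ov{\Q}$. An endomorphism $f:X\to X$ is \emph{polarized} if $f^*L\simeq qL$ for an ample line bundle $L$ and an integer $q\geq 2$. Zhang \cite{Zh95b} extended $L$ to a nef adelic line bundle $\ov L$ with $f^*\ov L\simeq q\ov L$. The \emph{canonical height} of a $k$-dimensional subvariety $V$ is
\[
\hh(V)=\frac{(\ov L^{k+1}\cdot V)}{(k+1)(L^k\cdot V)}\geq 0.
\]
It vanishes exactly when, for every $\varepsilon>0$, the points of height less than $\varepsilon$ are Zariski dense in $V$.

This height controls the higher arithmetic degrees of Dang, Ghioca, Hu, Lesieutre and Satriano \cite{DGHLS}, which measure how fast the arithmetic complexity of $f^n$ and of the cycles $f^n_*V$ grows. For $k<d$, Song \cite[Proposition 5.5]{Song} showed that
\begin{equation}\label{SongFormula}
\alpha_{k+1}(f)=q^{k+1},\qquad
\alpha_{k+1}(f,V)=\begin{cases}q^{k+1}&\text{if }\hh(V)>0,\\ q^k&\text{if }\hh(V)=0.\end{cases}
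\end{equation}
In \cite[Problem 5.7]{Song}, Song asked for geometric or dynamical conditions under which these two degrees agree. For polarized maps, the task is thus to describe the subvarieties of height zero.

A point has height zero if and only if it is preperiodic. Zhang \cite{Zh95b} conjectured the same for subvarieties, but Ghioca, Tucker and Zhang \cite{GTZ} found a curve of height zero with dense orbit. The following consequence of Zhang's conjecture is not affected by their example.

\begin{conj}[Dynamical Bogomolov]\label{Bog}
If $\hh(V)=0$, then the preperiodic points of $f$ lying on $V$ are Zariski dense in $V$.
\end{conj}

Conjecture \ref{Bog} is what separates the Bogomolov problem from the Manin--Mumford problem, which asks for a list of the subvarieties with dense preperiodic points. It is known for tori \cite{Zh95a} and for abelian varieties \cite{Ull,Zh98}, where the proofs use the group law. Ghioca, Nguyen and Ye \cite{GNY} treated endomorphisms of $(\PP^1)^N$ through the symmetries of one-dimensional Julia sets. Dujardin, Favre and Ruggiero \cite{DFR} studied curves under regular polynomial maps of the plane, subject to a condition at infinity. For Manin--Mumford statements about very general and general maps, see Fakhruddin \cite{Fak} and Gauthier--Taflin \cite{GT}.

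\subsection{Definitions and main results}

\begin{definition}
A polarized endomorphism of a normal projective variety is \emph{post-critically finite} (PCF) if every component of its ramification divisor is preperiodic.
\end{definition}

On $\PP^N$ this is the usual notion. The class contains the polarized endomorphisms of abelian varieties, power maps and Latt\`es maps. It also contains many maps with no group or product structure behind them, such as those of Forn\ae ss--Sibony \cite{FS} and those which Koch \cite{Koch} obtained from Teichm\"uller theory in all dimensions.

\begin{thm}[Theorem \ref{Main2}]\label{Main}
Let $f$ be a PCF polarized endomorphism of a normal projective variety $X$ over $\ov{\Q}$, and let $V\subsetneq X$ be a subvariety of dimension $k$. The following are equivalent:
\begin{enumerate}
\item $\hh(V)=0$;
\item the preperiodic points of $f$ are Zariski dense in $V$;
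\item $\alpha_{k+1}(f,V)<\alpha_{k+1}(f)$.
\end{enumerate}
\end{thm}

The example of \cite{GTZ} is PCF, so (2) cannot be replaced by the preperiodicity of $V$. In Section \ref{SecMain} we prove the theorem more generally for towers of curve fibrations over a PCF map. The maps on the fibers are arbitrary.

The proof is an induction on $\dim V$, so we have to produce many smaller subvarieties of height zero inside $V$. Equidistribution by itself gives only subvarieties of small height. The next result gives exact vanishing, and it does not assume that $f$ is PCF.

\begin{thm}[Theorem \ref{Exact2}]\label{Exact}
Let $f$ be any polarized endomorphism, and let $V$ be a subvariety of height zero with dense orbit. If $W\subset V$ has codimension one and the orbit of $W$ is not dense, then $\hh(W)=0$.
\end{thm}

To prove it, we follow the normalized total height $\sigma_n$ of the intersection of $f^n(V)$ with the orbit closure of $W$. Forward invariance makes $\sigma_n$ nondecreasing, while equidistribution gives $\limsup\sigma_n\leq 0$. The second fact is a relative of the semicontinuity of the Mahler measure along subtori used by Boyd \cite{Boyd}. A version of that semicontinuity for split polynomial maps appears in \cite{CLMMM}.

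\begin{definition}\label{DefAdm}
A polarized system $(X,f)$ is \emph{admissible} if it has a finite cover, in the sense of Section \ref{Notation}, which is irregular or has infinitely many preperiodic hypersurfaces.
\end{definition}

\begin{thm}[Corollary \ref{Step2}]\label{Step}
Let $(X,f)$ be admissible, and let $V$ be a subvariety of height zero with dense orbit. Then the proper subvarieties of $V$ of height zero have dense union in $V$.
\end{thm}

In particular, Conjecture \ref{Bog} holds for curves with dense orbit under any endomorphism of $\PP^N$ having an invariant hypersurface that is not totally invariant. The last ingredient is purely geometric.

\begin{thm}[Theorem \ref{Str2}]\label{Str}
Every PCF polarized system of positive dimension is admissible.
\end{thm}

Under assumptions on the singularities, finer structure theorems for the maps involved are due to Nakayama--Zhang \cite{NZ}, Greb--Kebekus--Peternell \cite{GKP} and Moraga--Y\'a\~nez--Yeong \cite{MYY}. We cannot make such assumptions, even for $X=\PP^N$, because the theorem is applied to orbit closures.

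We do not prove Conjecture \ref{Bog} for all polarized maps, and we do not solve the Manin--Mumford problem for PCF maps. The theorem of Ullmo and Zhang is an input to our proof.

\subsection{Organization of the paper}
Section \ref{SecExact} contains the proof of Theorem \ref{Exact}. Sections \ref{SecUnits} and \ref{SecFibers} treat the two alternatives in Definition \ref{DefAdm}, and together they give Theorem \ref{Step}. Section \ref{SecStr} is devoted to Theorem \ref{Str}. The induction and the applications are in Section \ref{SecMain}.

\subsection{Notation and Terminology}\label{Notation}

\textbf{1.} Varieties are integral and defined over $\ov{\Q}$, and we fix an embedding $\ov{\Q}\subset\C$. Subvarieties are closed and irreducible. A \emph{hypersurface} is a subvariety of codimension one. ``Dense'' refers to the Zariski topology. A sequence of points or subvarieties of $X$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. A projective variety is \emph{irregular} if $H^1(X',\mO_{X'})\neq0$ for a resolution $X'$.

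\textbf{2.} The orbit of $V$ is $\bigcup_{n\geq0}f^n(V)$. If it is dense, then a subsequence of $(f^n(V))$ is generic, since $X$ has countably many closed subsets. A hypersurface is preperiodic exactly when its orbit is not dense. We have $\hh(f(V))=q\hh(V)$, so preperiodic subvarieties have height zero.

\textbf{3.} A \emph{finite cover} of $(X,f)$ is a finite surjective morphism $\pi:X'\to X$ from a normal variety, with an endomorphism $f'$ of $X'$ such that $\pi\circ f'=f^m\circ\pi$ for some $m\geq1$. It is polarized by $\pi^*L$, and $\hh(Y)=\hh(\pi(Y))$ for $Y\subset X'$. If $V$ has dense orbit, then so does each $f^n(V)$, under every iterate of $f$. The same is true of each component of $\pi^{-1}(V)$ that maps onto $V$.

\textbf{4.} We use adelic line bundles as in \cite{Zh95b,YZ}. \emph{Nef} means that the metrics are semipositive and the heights of points are nonnegative. We compute over a number field $K$ over which all the data are defined. Arithmetic intersection numbers are divided by $[K:\Q]$, and $n_v=[K_v:\Q_v]/[K:\Q]$. Measures at a place $v$ live on the analytification over $\C_v$. As in \cite{Song}, $\ov A(t)$ is $\ov A$ with its archimedean metrics multiplied by $e^{-t}$. For $Y\subset X$ of dimension $k$, we write $\mu_{Y,v}=c_1(\ov L|_Y)_v^k/(L^k\cdot Y)$.

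\section{Divisors on subvarieties of height zero}\label{SecExact}

We need three standard facts.

\begin{thm}\label{Known}
Let $\ov A$ be a nef adelic line bundle on a projective variety $Y$ of dimension $k$.
\begin{enumerate}
\item \textup{(Zhang \cite[\S1]{Zh95b})} Suppose $A$ is ample. For every $c<h_{\ov A}(Y)$, some multiple $nA$ has a nonzero section $s$ with $\sum_vn_v\log\|s\|_{v,\sup}\leq-nc$. Moreover, $h_{\ov A}(Y)=0$ if and only if $Y$ has a generic sequence of points whose heights tend to $0$.
\item \textup{(Yuan \cite{Yuan})} Suppose $A$ is ample. The Galois orbits of such a sequence equidistribute to $c_1(\ov A)_v^k/(A^k)$ at every place $v$.
\item \textup{(Chambert-Loir--Thuillier \cite[Th\'eor\`eme 4.1]{CT})} Let $s$ be a nonzero rational section of an integrable adelic line bundle $\ov E$. Then $\log\|s\|_v$ is integrable for $c_1(\ov A)_v^k$, and
\[
(\ov A^k\cdot\ov E)=(\ov A^k\cdot\di(s))-\sum_vn_v\int\log\|s\|_v\,c_1(\ov A)_v^k.
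\]
In particular, these measures give no mass to proper subvarieties.
\end{enumerate}
\end{thm}

In the rest of this section, $(X,f,L)$ is an arbitrary polarized system.

\begin{lem}\label{Limit}
Let $(V_i)$ be a generic sequence of subvarieties of $X$ of height zero, all defined over $K$.
\begin{enumerate}
\item At every place, $\mu_{V_i,v}\to\mu_{X,v}$ weakly.
\item Let $\pi:\wt X\to X$ be a projective birational morphism. Let $\ov M$ be a nef adelic line bundle on $\wt X$ such that $\pi^*L+tM$ is ample for all $t>0$. For a $k$-dimensional subvariety $Y$ meeting the locus over which $\pi$ is an isomorphism, with strict transform $\wt Y$, put
\[
\tau(Y)=\frac{(\pi^*\ov L^k\cdot\ov M\cdot\wt Y)}{(L^k\cdot Y)}.
\]
Then $\liminf\tau(V_i)\geq\tau(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a continuous function $\phi$. By Theorem \ref{Known} on $V_i$, we can choose $x_i\in V_i$ with $\hh(x_i)<1/i$ such that the average of $\phi$ over the Galois orbit of $x_i$ is within $1/i$ of $\int\phi\,d\mu_{V_i,v}$. Enumerate the proper closed subsets of $X$. We may also require $x_i$ to avoid those among the first $i$ that do not contain $V_i$. Then $(x_i)$ is generic in $X$, and Theorem \ref{Known}(2) on $X$ gives the claim.

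(2) For rational $t>0$, put $\ov A_t=\pi^*\ov L+t\ov M$. Since $(\ov L^{d+1})=0$, we have
\[
h_{\ov A_t}(\wt X)=t\,\tau(X)+O(t^2).
\]
Take $c<h_{\ov A_t}(\wt X)$ and a section $s$ as in Theorem \ref{Known}(1). For large $i$, it does not vanish identically on $\wt V_i$. With $k=\dim V_i$, Theorem \ref{Known}(3) and $\hh(V_i)=0$ give
\[
t\,\tau(V_i)=\frac{(\pi^*\ov L^k\cdot\ov A_t\cdot\wt V_i)}{(L^k\cdot V_i)}\geq c.
\]
Hence $\liminf\tau(V_i)\geq\tau(X)+O(t)$. Now let $t\to0$.
\end{proof}

\begin{thm}\label{Exact2}
Let $V\subset X$ be a subvariety of height zero with dense orbit. If $W\subset V$ has codimension one and the orbit of $W$ is not dense, then $\hh(W)=0$.
\end{thm}

\begin{proof}
Let $B\subsetneq X$ be the closure of the orbit of $W$, and let $\fb$ be its radical ideal sheaf. Since $f(B)\subset B$, the inverse image ideal $f^*\fb$ is contained in $\fb$. Put $V_n=f^n(V)$. No $V_n$ lies in $B$, because the orbit of $V$ is dense.

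Let $Y\not\subset B$ be a subvariety of dimension $k$, with normalization $\nu:Y^\nu\to Y$. Define
\[
Y\cdot\fb=\nu_*\sum_P\ord_P(\fb)\,P,\qquad
\sigma(Y)=\frac{(\ov L^k\cdot(Y\cdot\fb))}{(L^k\cdot Y)}\geq0,
\]
where $P$ runs over the prime divisors of $Y^\nu$. The subvariety $W$ occurs in $V\cdot\fb$ with a positive coefficient. It therefore suffices to prove that $\sigma(V)=0$.

We first show that $\sigma(V_n)$ is nondecreasing. Let $k=\dim V$, and let $\delta$ be the degree of the finite map $V_n^\nu\to V_{n+1}^\nu$. Then $f_*(V_n\cdot f^*\fb)=\delta\,(V_{n+1}\cdot\fb)$, so the projection formula gives
\[
\delta\,(\ov L^k\cdot(V_{n+1}\cdot\fb))=q^k(\ov L^k\cdot(V_n\cdot f^*\fb)),\qquad
\delta\,(L^k\cdot V_{n+1})=q^k(L^k\cdot V_n).
\]
The cycle $V_n\cdot f^*\fb-V_n\cdot\fb$ is effective and $\ov L$ is nef. Hence
\begin{equation}\label{Mono}
\sigma(V_{n+1})\geq\sigma(V_n).
\end{equation}

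Next we bound the limit. Choose sections $s_0,\dots,s_r$ generating $\fb\otimes mL$ for some $m$, and put $g_v=-\log\max_j\|s_j\|_v$. Let $\pi:\wt X\to X$ be the blow-up of $\fb$, with exceptional divisor $E$. The $s_j$ embed $\wt X$ in $X\times\PP^r$. Let $\ov M$ be the pull-back of $\mO_{\PP^r}(1)$ with its standard adelic metric, defined by the maximum of the coordinates. It satisfies the hypothesis of Lemma \ref{Limit}(2).

The adelic line bundle $m\pi^*\ov L-\ov M$ extends $\mO(E)$, and the canonical section has norm $e^{-g_v}$. Also $\pi_*(E\cdot\wt Y)=Y\cdot\fb$. For every $Y\not\subset B$ of height zero, Theorem \ref{Known}(3) thus yields
\begin{equation}\label{Balance}
\sigma(Y)+\tau(Y)+\sum_vn_v\int g_v\,d\mu_{Y,v}=0.
\end{equation}

Take a generic subsequence $(V_{n_i})$. Each $g_v$ is the increasing limit of the continuous functions $\min\{g_v,T\}$, and $g_v\geq0$ for almost all $v$. By Lemma \ref{Limit}(1) and Fatou's lemma,
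\[
\liminf_i\sum_vn_v\int g_v\,d\mu_{V_{n_i},v}\geq\sum_vn_v\int g_v\,d\mu_{X,v}.
\]
Apply \eqref{Balance} to $V_{n_i}$ and to $X$, and use Lemma \ref{Limit}(2). We obtain
\[
\limsup_i\sigma(V_{n_i})\leq\sigma(X).
\]
The cycle $X\cdot\fb$ is a sum of hypersurfaces contained in $B$. They are preperiodic, so $\sigma(X)=0$. By \eqref{Mono}, $\sigma(V)=0$.
\end{proof}

\section{Preperiodic hypersurfaces and units}\label{SecUnits}

Theorem \ref{Exact2} applies to the divisors cut on $V$ by preperiodic hypersurfaces. It could happen, however, that infinitely many hypersurfaces cut out only finitely many divisors. We now exclude this.

Let $\mu$ be the canonical measure on $X(\C)$. On a resolution of $X$, the map $f$ is a rational map whose topological degree $q^d$ exceeds its other dynamical degrees. The following is therefore a special case of Guedj's results.

\begin{thm}[\cite{Gue}]\label{Guedj}
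The measure $\mu$ is invariant and mixing. The repelling periodic points of $f$ in the smooth locus are dense in $X$.
\end{thm}

Suppose that $X$ is normal. Let $\mathcal U$ be the group of nonzero rational functions on $X$ whose divisors are supported on preperiodic hypersurfaces.

\begin{lem}\label{Modulus}
Assume that $X$ is not irregular and has infinitely many preperiodic hypersurfaces. Then there is $\varphi\in\mathcal U$ such that $|\varphi|$ is not $\mu$-almost everywhere constant.
\end{lem}

\begin{proof}
Suppose that there is no such $\varphi$. Let $X'$ be a resolution of $X$, and let $X''$ be the complex conjugate of $X'_\C$. Lift $\mu$ to $X'(\C)$, and push it forward to $(X'\times X'')(\C)$ by $z\mapsto(z,\bar z)$. Let $\Gamma$ be a complex subvariety of the product of minimal dimension among those with positive measure. Both projections $p_1,p_2$ from $\Gamma$ are surjective, since $\mu$ gives no mass to proper subvarieties.

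For $\varphi\in\mathcal U$, the rational function $p_1^*\varphi\cdot p_2^*\ov\varphi$ is constant on a subset of $\Gamma$ of positive measure. By minimality, it is constant on $\Gamma$.

Let $\mathcal D$ be the free group generated by the exceptional divisors of $X'\to X$ and the strict transforms of the preperiodic hypersurfaces. Define a homomorphism from $\mathcal D$ to the group of divisors on the normalization of $\Gamma$ by
\[
\theta(D)=p_1^*D+p_2^*\ov D.
\]
We have just seen that $\theta$ vanishes on the principal elements of $\mathcal D$. Since $X$ is not irregular, $\mathrm{Pic}(X')$ is finitely generated. Hence $\theta(\mathcal D)$ is finitely generated, and it involves only finitely many prime divisors. But every prime $D\in\mathcal D$ is the image under $p_1$ of a component of $\theta(D)$. So there are finitely many such $D$, a contradiction.
\end{proof}

\begin{thm}\label{Units}
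Assume that $X$ is normal, is not irregular, and has infinitely many preperiodic hypersurfaces. Let $V$ be a subvariety of height zero with dense orbit. Then infinitely many subvarieties of codimension one in $V$ have height zero.
\end{thm}

\begin{proof}
Suppose that there are finitely many, and let $r$ be the number of prime divisors of $V^\nu$ lying over them. Take any $\varphi\in\mathcal U$, and let $B$ be the union of the orbits of its zeros and poles. The closed sets $f^{-j}(B)$ are proper, forward invariant and increasing. None of them contains $V$.

The function $\varphi\circ f^j$ is a unit outside $f^{-j}(B)$. By Theorem \ref{Exact2}, its divisor on $V^\nu$ is supported on our $r$ prime divisors. So any $r+1$ of these functions are multiplicatively dependent on $V$ modulo constants.

Put $\psi=\log|\varphi|$ and $\Omega=(X\setminus f^{-r}(B))(\C)$. Applying the dependence to the indices $n,\dots,n+r$, we find a unit vector $a^{(n)}\in\mathbb R^{r+1}$ such that
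\[
\sum_{j=0}^ra^{(n)}_j\,\psi\circ f^j\quad\text{is constant on } f^n(V)\cap\Omega.
\]
Pass to a generic subsequence of $(f^n(V))$ along which $a^{(n)}$ tends to a unit vector $a$. By Lemma \ref{Limit}(1), every point of $\mathrm{supp}\,\mu$ is a limit of points $x_n\in f^n(V)(\C)$ along this subsequence. The functions $\psi\circ f^j$, $j\leq r$, are continuous on $\Omega$. Hence $\sum_ja_j\,\psi\circ f^j$ is constant on $\Omega\cap\mathrm{supp}\,\mu$, which has full measure.

It follows that $1$ and all the functions $\psi\circ f^j$ span a finite-dimensional subspace of $L^1(\mu,\C)$. Composition with $f$ is an isometry of this subspace, so it is diagonalizable. Since $\mu$ is mixing, all eigenfunctions are constant. Thus $\psi$ is almost everywhere constant. As $\varphi\in\mathcal U$ was arbitrary, this contradicts Lemma \ref{Modulus}.
\end{proof}

\section{Fibers over torsion points}\label{SecFibers}

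An irregular variety may have no preperiodic hypersurface at all. In this case we cut $V$ by fibers of the Albanese map, using the following results.

\begin{thm}\label{Known2}\leavevmode
\begin{enumerate}
\item \textup{(Ullmo \cite{Ull}, Zhang \cite{Zh98})} A subvariety of an abelian variety with N\'eron--Tate height zero is a torsion translate of an abelian subvariety.
\item \textup{(Yuan's inequality, \cite[Theorem 2.2]{Yuan}, \cite[\S5.2]{YZ})} Let $\ov A,\ov N$ be nef adelic line bundles on a projective variety of dimension $r$. If $(\ov A^{r+1})>(r+1)(\ov A^r\cdot\ov N)$, then $\ov A-\ov N$ is big. In particular, $h_{\ov N}\leq h_{\ov A}$ on a dense open subset.
\item \textup{(Calabi theorem, \cite[Corollary 1.2]{YZ17})} At any place, two continuous semipositive metrics on an ample line bundle with the same Monge--Amp\`ere measure are proportional.
\item \textup{(\cite[Theorem 1.2(2)]{CMZ})} If $(X,f)$ is normal and polarized, the Albanese map $a:X\dashrightarrow A$ is dominant. The induced endomorphism of $A$ is polarized with the same $q$.
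\end{enumerate}
\end{thm}

The last step of the next proof follows the method by which Yuan and Zhang \cite{YZ17} compare two canonical heights.

\begin{prop}\label{Fiber}
Let $(X,f,L)$ be polarized and let $V\subset X$ be a subvariety. Let $p:V\to B$ be a surjective morphism to an abelian variety of dimension $r\geq1$. Let $\ov M$ be a symmetric ample line bundle on $B$ with its canonical metric. Suppose that $V$ has a generic sequence $(x_i)$ with $\hh(x_i)+h_{\ov M}(p(x_i))\to0$. Then, for every torsion point $b$ in some dense open subset of $B$, all components of $V_b=p^{-1}(b)$ have height zero.
\end{prop}

\begin{proof}
Put $e=\dim V-r$. By Theorem \ref{Known}(1), the top self-intersection of $\ov L+p^*\ov M$ on $V$ is zero. All its mixed terms are nonnegative, so
\begin{equation}\label{Mixed}
(\ov L^{e+1}\cdot p^*\ov M^r\cdot V)=0.
\end{equation}

\emph{Step 1: the height of the fibers.} We may assume that $L$ is very ample. Let $c_n$ be the rational map from $B$ to a projective space which sends $b$ to the Chow form of $f^n_*[V_b]$. Let $\pi:B_1\to B$ be the normalization of the graph of $c_0$, and put $N=c_0^*\mO(1)$ on $B_1$. Then $\pi^*M+sN$ is ample for all $s>0$. We claim that $N$ has a nef adelic metric such that
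\begin{equation}\label{Deligne}
h_{\ov N}(b)=(\ov L^{e+1}\cdot[V_b])\ \text{ for general }b,\qquad(\ov N\cdot\pi^*\ov M^r)=0.
\end{equation}

Choose a resolution $\rho:B_2\to B_1$ over which the strict transform of $V$ is flat. The Deligne pairing of $e+1$ copies of $\ov L$ is a nef adelic line bundle on $B_2$, compatible with base change and with the projection formula \cite[Chapter 4]{YZ}. By \eqref{Mixed}, it satisfies \eqref{Deligne} on $B_2$. It remains to descend it to $B_1$.

The metric of $\ov L$ is the uniform limit of those of $q^{-n}(f^n)^*\ov{\mO}(1)$. The Deligne pairing of $\ov\mO(1)$ is the Chow line bundle with its Chow metric \cite[\S1]{Zh96}. So our pairing extends $\rho^*N$, and it is the uniform limit of the semipositive bundles $q^{-n(e+1)}c_n^*\ov\mO(1)$. Each $c_n^*\mO(1)$ is a multiple of $\rho^*N$. Hence $c_n$ is constant on the fibers of $\rho$ and factors through $B_1$. The approximating metrics, and their limit, are thus semipositive metrics on $N$. This proves the claim.

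\emph{Step 2: generic torsion points are small for $\ov N$.} Fix an integer $C$ with $C(M^r)>r(\pi^*M^{r-1}\cdot N)$. For $\varepsilon>0$, put $\ov A=(C\pi^*\ov M)(\varepsilon)$. By \eqref{Deligne},
\[
(\ov A^{r+1})=(r+1)\varepsilon C^r(M^r),\qquad
(\ov A^r\cdot\ov N)=r\varepsilon C^{r-1}(\pi^*M^{r-1}\cdot N).
\]
Yuan's inequality gives $h_{\ov N}\leq Ch_{\ov M}+\varepsilon$ on a dense open subset. So $h_{\ov N}(b_i)\to0$ for every generic sequence $(b_i)$ of torsion points. We fix such a sequence.

\emph{Step 3: $\pi$ is an isomorphism.} We work over $\C$. The form $\omega=c_1(\ov M)$ is a translation-invariant K\"ahler form. Apply Theorem \ref{Known}(2) to $(b_i)$, first for $\ov M$ and then for $\pi^*\ov M+s\ov N$ with rational $s>0$. The limit measures do not charge proper subvarieties, so $(\pi^*\omega+s\,c_1(\ov N))^r$ is a constant multiple of $\pi^*\omega^r$.

Taking the coefficient of $s$, we see that the closed positive current $\Theta=\pi_*c_1(\ov N)$ satisfies $\Theta\wedge\omega^{r-1}=c\,\omega^r$ for a constant $c$. Write $\Theta=\theta+dd^cu$ with $\theta$ translation-invariant. Then the Laplacian of $u$ is constant on a compact torus, so $u$ is constant and $\Theta$ is smooth.

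Locally write $c_0=[R_0:R_1:\cdots]$ with coprime holomorphic functions $R_j$. Their common zeros have codimension at least two. Away from these zeros, and hence everywhere, $\Theta$ has a potential of the form $\log\max|R_j|+O(1)$. Since $\Theta$ is smooth, the $R_j$ have no common zero. Thus $c_0$ is a morphism and $B_1=B$.

\emph{Step 4: conclusion.} Put $\ov H=\ov M+\ov N+[-1]^*\ov N$. It is nef, and $H$ is symmetric and ample. Let $\ov H_0$ be $H$ with its canonical metric. By Step 2, the heights of $b_i$ tend to zero for both $\ov H$ and $\ov H_0$. By Theorem \ref{Known}(2), the two bundles have the same Monge--Amp\`ere measure at every place.

The Calabi theorem now shows that $h_{\ov H}-h_{\ov H_0}$ is constant. Evaluating along $(b_i)$ shows that the constant is zero. For every torsion point $b$, we get $0\leq h_{\ov N}(b)\leq h_{\ov H}(b)=0$. The proposition follows from \eqref{Deligne}.
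\end{proof}

\begin{thm}\label{Irr}
Assume that $X$ is normal and irregular. Let $V$ be a subvariety of height zero with dense orbit. Then the proper subvarieties of $V$ of height zero have dense union in $V$.
\end{thm}

\begin{proof}
Let $a:X\dashrightarrow A$ be the Albanese map, and let $g$ be the induced polarized endomorphism of $A\neq0$. Take a fixed point of $g$ as the origin. Then $g^*M\simeq qM$ for a symmetric ample $M$, and the canonical height of $g$ is the N\'eron--Tate height $h_{\ov M}$.

There are a dense open set $X^\circ$ on which $a$ is defined and a constant $C$ such that $h_{\ov M}\circ a\leq C\hh+C$ on $X^\circ$. Replacing $V$ by a forward image, we may assume that $V$ meets $X^\circ$. Let $(x_i)$ be a generic sequence in $V$ with $\hh(x_i)\to0$. For each of the infinitely many $n$ such that $f^n(V)$ meets $X^\circ$, we have
\[
q^nh_{\ov M}(a(x_i))=h_{\ov M}(a(f^n(x_i)))\leq Cq^n\hh(x_i)+C\qquad(i\gg0).
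\]
Hence $h_{\ov M}(a(x_i))\to0$. By Theorem \ref{Known2}(1), the closure $B$ of $a(V)$ is a torsion translate of an abelian subvariety. It is not a point, since a torsion point has a finite $g$-orbit while $V$ has a dense orbit.

The closure in $X\times A$ of the graph of $a$ is invariant under $f\times g$, and it is polarized by $L+M$. Apply Proposition \ref{Fiber} to the strict transform of $V$ in this graph and to its projection onto $B$, composed with a torsion translation. The fibers over general torsion points have dense union. Their components project to proper subvarieties of $V$, which have height zero by Theorem \ref{Known}(1).
\end{proof}

\begin{cor}\label{Step2}
Let $(X,f)$ be admissible, and let $V$ be a subvariety of height zero with dense orbit. Then the proper subvarieties of $V$ of height zero have dense union in $V$.
\end{cor}

\begin{proof}
Pass to a finite cover as in Definition \ref{DefAdm}, and to a component of the preimage of $V$ that maps onto $V$. Use Theorem \ref{Irr} if the cover is irregular, and Theorem \ref{Units} if it is not.
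\end{proof}

\section{Admissibility of post-critically finite maps}\label{SecStr}

\begin{thm}\label{Str2}
Every PCF polarized system $(X,f)$ of dimension $d>0$ is admissible.
\end{thm}

We argue by contradiction. Throughout this section, we assume that $(X,f)$ is PCF and not admissible. We take $L$ very ample and replace $f$ by iterates freely. The plan is to show that $f$ is an expanding self-covering of an open subset of a finite cover, and then to use the fundamental group of that subset.

Let $\Delta$ be the sum of the finitely many preperiodic hypersurfaces. The set of its components is closed under images and preimages. After iteration, each component $D$ therefore satisfies $f^{-1}(D)=D$. Intersecting with $L^{d-1}$ gives $f^*D=qD$. Since $f$ is PCF, its ramification divisor is $(q-1)\Delta$, and so
\begin{equation}\label{LogEtale}
K_X+\Delta\sim f^*(K_X+\Delta).
\end{equation}

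The first lemma adapts arguments from \cite{NZ,BH,BG}.

\begin{lem}\label{Smooth}
The divisor $K_X+\Delta$ is $\Q$-linearly trivial. The non-klt locus $\Sigma$ of $(X,\Delta)$ satisfies $f^{-1}(\Sigma)=\Sigma$. After passing to a PCF finite cover, $U=X\setminus\Sigma$ is smooth and $f:U\to U$ is \'etale.
\end{lem}

\begin{proof}
Since $X$ is not irregular, its class group $\mathrm{Cl}(X)$ is finitely generated. Fix a norm on $\mathrm{Cl}(X)_{\mathbb R}$. A hypersurface of degree $\delta$ lies in a member of $|\delta L|$. Its strict transform on a fixed resolution thus has degree $O(\delta)$, and its class has norm $O(\delta)$. As $f_*$ multiplies degrees of divisors by $q^{d-1}$, we get $\|f_*^n\|=O(q^{(d-1)n})$. But \eqref{LogEtale} gives $f_*(K_X+\Delta)\sim q^d(K_X+\Delta)$. So $K_X+\Delta$ is torsion.

Let $A(v)$ be the log discrepancy for $(X,\Delta)$ of a divisorial valuation $v$, where we allow any positive scaling of $v$. Put $(f_*v)(t)=v(t\circ f)$. By \eqref{LogEtale} and the proof of \cite[Proposition 5.20]{KM},
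\begin{equation}\label{Discrep}
A(f_*v)=A(v).
\end{equation}
The set $\Sigma$ is the union of the centers of the valuations with $A(v)\leq0$. Since $X$ is normal, each component of the preimage of the center of $v$ is the center of some $w$ with $f_*w=v$. Hence $f^{-1}(\Sigma)=\Sigma$.

The variety $U$ is klt, and $f:U\to U$ is \'etale in codimension one. By purity, it is \'etale over $U_{\mathrm{reg}}$. So $f^{-1}(U_{\mathrm{reg}})$ is an open subset of $U_{\mathrm{reg}}$ with complement of codimension at least two. Thus $f$ induces an endomorphism of the finitely generated group $\Gamma=\pi_1(U_{\mathrm{reg}}(\C))$.

Let $\Gamma_m$ be the intersection of all subgroups of index at most $m$. It has finite index, and every endomorphism of $\Gamma$ maps it into itself. Let $X_m$ be the normalization of $X$ in the corresponding cover, and let $U_m$ be the preimage of $U$. Then $f$ lifts to an endomorphism $f_m$ of $X_m$ which is \'etale in codimension one on $U_m$. So $(X_m,f_m)$ is a PCF finite cover. Its divisor $\Delta$ and its set $\Sigma$ are the reduced preimages of those of $X$.

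By \cite[Theorem 1.5]{GKP}, a klt variety $U$ has a finite cover $U'$, \'etale in codimension one, with the following property: every normal finite cover of $U'$ that is \'etale in codimension one is \'etale. For large $m$, the map $U_m\to U$ factors through $U'$. Then $U_m\to U'$ and its composite with $f_m$ are \'etale, so $f_m$ is \'etale on $U_m$.

The singular locus of $U_m$ is then totally invariant. If it were nonempty, one of its components $Y$ would be totally invariant under an iterate $f_m^n$. By \'etaleness, $f_m^n|_Y$ would have degree $q^{dn}$. But its degree is $q^{n\dim Y}$. So $U_m$ is smooth.
\end{proof}

We replace $X$ by this cover. A totally invariant subvariety need not be attracting in general. The non-klt locus is, as we now show.

\begin{lem}\label{Attract}
Let $\fa$ be the radical ideal sheaf of $\Sigma$. Then $(f^n)^*\fa\subset\fa^2$ for some $n\geq1$.
\end{lem}

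\begin{proof}
We may assume that each component of $\Sigma$ is totally invariant. On a normal variety, the symbolic powers of a radical ideal are cofinal with its ordinary powers. For prime ideals this goes back to Zariski (see \cite{Sch}), and the general case follows by the Artin--Rees lemma.

So let $(R,\fm)$ be the local ring at the generic point of a component of $\Sigma$, of codimension $c$. Write $\ord$ for the $\fm$-adic order, and put $\fm_n=(f^n)^*\fm\cdot R$. It suffices to prove that $a_n=\ord(\fm_n)$ tends to infinity. This is clear if $c=1$, so assume $c\geq2$. The finite map $(f^n)^*:R\to R$ has degree $q^{dn}$ and residue degree $q^{(d-c)n}$. The Hilbert--Samuel multiplicities therefore satisfy
\begin{equation}\label{Mult}
e(\fm_n)=q^{cn}e(\fm).
\end{equation}

Let $\mathcal V$ be the set of divisorial valuations centered at $\fm$ with $A(v)\leq0$. It is nonempty, and by \eqref{Discrep} it contains every $w$ with $f_*w\in\mathcal V$. We claim that there is an integer $C$ such that
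\begin{equation}\label{Izumi}
v(t)\leq C\,v(\fm)\ord(t)\qquad(v\in\mathcal V,\ 0\neq t\in R).
\end{equation}
Take a log resolution $Y\to\mathrm{Spec}\,R$ of $\fm$ that is an isomorphism away from the closed point, with exceptional components $E_j$. We have $A(v)=A_Y(v)-v(F)$ for a $\Q$-divisor $F$ supported on the $E_j$. Hence $A_Y(v)\leq C_1v(\fm)$ on $\mathcal V$. If $\xi$ is the center of $v$ on $Y$, then $v(t)\leq A_Y(v)\ord_\xi(t)$ by \cite[Proposition 5.10]{JM}.

Now write $\di(t)=\sum m_jE_j+T$ on $Y$, with $T$ the strict transform. Izumi's theorem \cite{Rees} gives $m_j\leq C_2\ord(t)$. So the effective divisors $T|_{E_j}$ have degree $O(\ord(t))$, which bounds their multiplicities. Thus $\ord_\xi(t)\leq C_3\ord(t)$, uniformly in $\xi$. This proves \eqref{Izumi}.

Fix $v\in\mathcal V$ with $v(\fm)=1$. If $f^n_*w=v$, then \eqref{Izumi} gives $1=w(\fm_n)\leq Ca_nw(\fm)$. Let $t\in\fm$, and write its characteristic equation over $(f^n)^*R$ as
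\[
t^N+\sum_{i=1}^N(f^n)^*(b_i)\,t^{N-i}=0,\qquad b_i\in R.
\]
Every extension of $v$ takes a value at least $1/(Ca_n)$ on $t$. So $v(b_i)\geq i/(Ca_n)$, and \eqref{Izumi} gives $\ord(b_i)\geq i/l$ with $l=C^2a_n$.

The equation now shows that $u(t)\geq u(\fm_n)/l$ for every valuation $u$ that is nonnegative on $R$. Hence $\fm^l$ lies in the integral closure of $\fm_n$, and $e(\fm_n)\leq l^ce(\fm)$. Comparing with \eqref{Mult}, we get $a_n\geq q^n/C^2$.
\end{proof}

The next proof combines Ueda's normality argument for inverse branches \cite{Ueda} with Franks' argument for expanding maps (see \cite{Gro}).

\begin{lem}\label{Growth}
The group $\Gamma=\pi_1(U(\C))$ is infinite and has polynomial growth.
\end{lem}

\begin{proof}
The connected coverings $f^n:U\to U$ have unbounded degree, so $\Gamma$ is infinite. By Theorem \ref{Guedj}, we may assume that $f$ has a repelling fixed point $o\in U$. Let $p:\wt U\to U(\C)$ be the universal cover. Then $f$ lifts to an automorphism of $\wt U$ with a repelling fixed point. The basin $\Omega\subset\wt U$ of this point for the inverse automorphism is biholomorphic to $\C^d$ \cite[Appendix]{RR}.

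We first show that the inverse branches contract. A branch of order $n$ is a holomorphic map $\psi:\wt U\to U(\C)$ with $f^n\circ\psi=p$. Let $\widehat X\subset\C^{m+1}\setminus\{0\}$ be the cone over $X$. The map $f$ lifts to a self-map $F$ of $\widehat X$, homogeneous of degree $q$. The canonical metric gives a function $G=\log\|\cdot\|+O(1)$ on $\widehat X$ with $G\circ F=qG$.

Over a ball in $\wt U$, or over $\Omega$, choose a holomorphic lift $\widehat p$ of $p$ to $\widehat X$. By extracting a root of a unit, we can lift $\psi$ to a map $\widehat\psi$ with $F^n\circ\widehat\psi=\widehat p$. Then
\[
G\circ\widehat\psi=q^{-n}\,G\circ\widehat p.
\]
By Montel's theorem, the branches form a normal family of maps to $X(\C)$. A limit of branches of order $n\to\infty$ has a bounded lift on $\Omega\simeq\C^d$. It is therefore constant on $\Omega$, and hence on $\wt U$. So the derivatives of all branches of order $n$ tend to zero locally uniformly, in the Fubini--Study metric.

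Let $s_j$ be sections generating $\fa\otimes lL$ for some $l$, and put $\delta=\max\|s_j\|$. By Lemma \ref{Attract}, we may assume that $\delta\circ f\leq C\delta^2$. For small $\varepsilon$, the compact set $Q=\{\delta\geq\varepsilon\}\subset U(\C)$ then satisfies $f^{-1}(Q)\subset Q$. It also contains loops at $o$ that generate $\Gamma$. After a further iteration, every lift under $f$ of a path in $Q$ has at most half its length.

For $\gamma\in\Gamma$, let $|\gamma|$ be the infimum of the lengths of the loops in $Q$ representing it. Put $\beta(T)=\#\{\gamma:|\gamma|\leq T\}$. This number is finite because $Q$ is a compact subset of a manifold. Choose loops $\gamma_1,\dots,\gamma_{q^d}$ in $Q$ whose lifts from $o$ end at the different points of $f^{-1}(o)$. For any loop $\gamma$ in $Q$, some $\gamma\gamma_i^{-1}$ lifts to a loop $\gamma'$ at $o$. Thus each $\gamma\in\Gamma$ can be written as
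\[
\gamma=f_*(\gamma')\gamma_i,\qquad|\gamma'|\leq|\gamma|/2+C'.
\]
It follows that $\beta(T)\leq q^d\beta(T/2+C')$, so $\beta$ is bounded by a polynomial. Since $|\gamma|$ is at most a constant times the word length, $\Gamma$ has polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Str2}]
By Gromov's theorem \cite{Gro}, $\Gamma$ has a nilpotent subgroup of finite index. For large $m$, the subgroup $\Gamma_m$ from the proof of Lemma \ref{Smooth} is therefore infinite, nilpotent and finitely generated. Its abelianization is infinite. Replacing $X$ by $X_m$, we may assume that $H^1(U(\C),\Q)\neq0$.

Let $X'\supset U$ be a smooth compactification whose boundary is a simple normal crossing divisor $\sum D_i$. There is an exact sequence
\[
H^1(X'(\C),\Q)\to H^1(U(\C),\Q)\to\bigoplus_i\Q D_i\to H^2(X'(\C),\Q).
\]
Since $X$ is not irregular, the first group vanishes and $\mathrm{Pic}(X')_\Q$ injects into the last. Hence a nontrivial combination of the $D_i$ is principal. In other words, $U$ has a nonconstant unit $\varphi$.

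The divisor of $\varphi$ on $X$ is supported on $\Delta$. After iteration, $f^*$ multiplies each component of $\Delta$ by $q$, so $\varphi\circ f=c\varphi^q$ for a constant $c$. Rescaling $\varphi$, we may assume $c=1$. For every root of unity $\zeta$, the closures of the components of $\{\varphi=\zeta\}\subset U$ are then preperiodic. This gives infinitely many preperiodic hypersurfaces, a contradiction.
\end{proof}

\section{The Bogomolov theorem and higher arithmetic degrees}\label{SecMain}

We need to know that the PCF property passes to periodic subvarieties. This is due to Sun and Zhao \cite[Lemma 2.3.2]{SZ} for $\PP^N$, to Dupuy, Levy, Tucker and Wang \cite{DLTW} for divisors, and to Le \cite{Le} for normal ambient varieties. We include a short argument for completeness.

\begin{lem}\label{Restrict}
Let $(X,f)$ be PCF, and let $Z$ be a subvariety with $f(Z)=Z$. Then the induced endomorphism of the normalization $Z^\nu$ is PCF.
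\end{lem}

\begin{proof}
Let $B$ be the union of the singular locus of $X$ and the orbit of the ramification divisor. By purity, every $f^n$ is \'etale over $X\setminus B$. Choose an algebraic Whitney stratification of $X$ compatible with $B$ and $Z$, and let $Z^\circ$ be the open stratum of $Z$. The pair $(X,B)$ is topologically locally trivial along $Z^\circ$, with conical normal slices.

Since $X$ is normal, the points of $f^{-n}(z)$ correspond to the connected components of $f^{-n}(N\setminus B)$, where $N$ is a conical neighborhood of $z$. By local triviality, their number is constant on $Z^\circ$. The map $f^n$ is finite and open, so $f^{-n}(Z^\circ)\to Z^\circ$ is a covering. As $Z^\circ$ is smooth, $f^n|_Z$ is \'etale over $Z^\circ$ for all $n$. All forward images of a ramification component in $Z^\nu$ therefore lie over $Z\setminus Z^\circ$. Such a component is preperiodic.
\end{proof}

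We say that a polarized system $(X,f)$ is a \emph{tower over a PCF map} if there are surjective equivariant morphisms of polarized systems
\[
(X,f)=(X_r,f_r)\to(X_{r-1},f_{r-1})\to\cdots\to(X_0,f_0)
\]
such that $f_0$ is PCF and all fibers of each arrow have dimension at most one. Taking $r=0$ gives the PCF maps. Taking $X_0$ to be a point gives iterated skew products of arbitrary one-dimensional maps.

\begin{thm}\label{Main2}
Let $(X,f)$ be a tower over a PCF map, and let $V\subsetneq X$ be a subvariety of dimension $k$. The following are equivalent:
\begin{enumerate}
\item $\hh(V)=0$;
\item the preperiodic points of $f$ are Zariski dense in $V$;
\item $\alpha_{k+1}(f,V)<\alpha_{k+1}(f)$.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (1) and (3) is \eqref{SongFormula}, and (2) implies (1) by Theorem \ref{Known}(1). It remains to prove that (1) implies (2).

We claim that every periodic subvariety $Z\subset X$ of positive dimension is admissible for an iterate of $f$. Let $i$ be the smallest index such that the image $Y$ of $Z$ in $X_i$ is not a point. If $i=0$, then $Y$ is admissible by Lemma \ref{Restrict} and Theorem \ref{Str2}. If $i>0$, then $Y$ is a curve. It has infinitely many periodic points, so it is admissible too.

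Let $Y'\to Y$ be a finite cover as in Definition \ref{DefAdm}. The product map sends the finitely many components of $Z\times_YY'$ that dominate $Z$ to one another, so one of them is periodic. Its normalization is a finite cover of $Z$ which maps equivariantly onto $Y'$. Irregularity pulls back under such a map, and so does the existence of infinitely many preperiodic hypersurfaces. This proves the claim.

Now assume $\hh(V)=0$, and argue by induction on $k$. The case $k=0$ follows from Northcott's theorem. For $k>0$, let $Z$ be a periodic subvariety of minimal dimension among those containing a forward image of $V$. Say $f^l(Z)=Z$ and $V'=f^m(V)\subset Z$.

The closure $T$ of the $f^l$-orbit of $V'$ equals $Z$. Otherwise the decreasing sequence $f^{ln}(T)$ would stabilize to a union of periodic subvarieties of smaller dimension, and one of them would contain a forward image of $V$.

By Corollary \ref{Step2} applied to $Z$, the proper subvarieties of $V'$ of height zero have dense union in $V'$. By induction, preperiodic points are dense in each of them, and hence in $V'$. The map $f^m:V\to V'$ is finite and surjective, so preperiodic points are dense in $V$.
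\end{proof}

The theorem can be restated as a height gap.

\begin{cor}
Let $(X,f)$ be a tower over a PCF map, and let $V\subsetneq X$ be a subvariety. There is $\varepsilon>0$ such that every $x\in V(\ov{\Q})$ with $\hh(x)<\varepsilon$ lies in the Zariski closure of the preperiodic points of $V$.
\end{cor}

\begin{proof}
The closures of the sets $\{x\in V(\ov{\Q}):\hh(x)<\varepsilon\}$ stabilize as $\varepsilon\to0$. Each component of the limit has height zero by Theorem \ref{Known}(1). Apply Theorem \ref{Main2} to these components.
\end{proof}

For PCF maps, what is left of Zhang's problem no longer involves heights. Theorem \ref{Exact2} gives additional information about it. A curve with dense orbit and infinitely many preperiodic points meets every proper periodic subvariety only at preperiodic points. This suggests the following question.

\begin{prb}
Let $f$ be a PCF polarized endomorphism of $X$, and let $V\subsetneq X$ have a dense orbit and dense preperiodic points. Must some finite cover of $(X,f)$ map equivariantly onto a nonzero abelian variety?
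\end{prb}

\end{document}
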